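\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\mtw}{\mathfrak{S}}
\newcommand{\Xb}{\overline X}
\newcommand{\Yb}{\overline Y}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ \emph{#1}}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[A sharp condition for boundary regularity]{A necessary and sufficient condition for boundary regularity in optimal transportation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the costs and the uniformly $c$-convex domains for which optimal maps between arbitrary positive H\"older densities are diffeomorphisms near the boundary. This happens if and only if the restriction of the cost to the product of the two boundaries satisfies the Ma-Trudinger-Wang inequality at oblique pairs of points. The inequality is not required in the interior, where the map may be discontinuous. In dimension two the condition is void, so singularities never reach the boundary. In every dimension it holds for the squared distance on small balls of any Riemannian manifold.
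\end{abstract}

\maketitle

\section{Introduction}

Consider probability densities $f$ and $g$ on bounded domains $X,Y\subset\R^n$, and a cost $c(x,y)$. The optimal transport map is the minimizer $T$ of
$$\int_X c(x,T(x))f(x)\,dx$$
among the maps pushing $f$ forward to $g$. For $c=-x\cdot y$, its behaviour at the boundary is described by a theorem of Caffarelli (see also \cite{U}).

\begin{theorem}\cite{C96}
If $c=-x\cdot y$, the domains are $C^2$ and uniformly convex, and the densities are positive and H\"older continuous on their closures, then $T:\Xb\to\Yb$ is a $C^{1,\alpha'}$ diffeomorphism for some $\alpha'>0$.
\end{theorem}

The hypotheses on the domains were later relaxed by Chen, Liu, and Wang \cite{CLW} and by Collins and Tong \cite{CT}.

For other costs, regularity is governed by the tensor of Ma, Trudinger, and Wang \cite{MTW},
\begin{equation}\label{mtw}
\mtw(\xi,\eta):=\sum\bigl(c_{ij,p}\,c^{p,q}\,c_{q,kl}-c_{ij,kl}\bigr)\xi^i\xi^j\eta^k\eta^l .
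\end{equation}
Here the comma separates $x$-derivatives from $y$-derivatives, and $(c^{p,q})=(c_{i,j})^{-1}$. The (weak) MTW condition asks that $\mtw(\xi,\eta)\ge0$ on $X\times Y$ whenever $\sum c_{i,j}\xi^i\eta^j=0$. Under this condition Trudinger and Wang \cite{TW} obtained global smoothness for smooth data on uniformly $c$-convex domains. Rough densities are treated in \cite{L,FKM,GK}, and boundary $C^{2,\gamma}$ regularity under the strict form of the condition in the recent paper \cite{HW}. Conversely, Loeper \cite{L} showed that if the condition fails then some smooth densities have a discontinuous optimal map. It does fail for many natural costs, for example for the squared distance as soon as one sectional curvature is negative.

Without the MTW condition, De Philippis and Figalli \cite{DF} proved that $T$ is smooth outside a closed null set. (For the quadratic cost on non-convex domains the dimension of this set is estimated in \cite{CLLLW}.) Their theorem gives no information at the boundary. There, Chen and Figalli \cite{CF} proved an $\e$-regularity theorem; see also \cite{MO}. They deduced global regularity for costs close to $-x\cdot y$, with a threshold depending on the densities, and so improved \cite{CGN}. They also asked whether, in general, the smallness hypotheses of their theorem are met at almost every boundary point.

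In this paper we determine exactly when $T$ is regular at \emph{every} boundary point, for all densities. On uniformly $c$-convex domains the necessary and sufficient condition is
\begin{equation}\label{intro}
\chi\,\mtw(\xi,\eta)+\II(\xi)\,\II^*(\eta)\ge0
\end{equation}
at the points of $\partial X\times\partial Y$ where the obliqueness $\chi$ is positive, for tangent vectors with $\sum c_{i,j}\xi^i\eta^j=0$. The quantities $\II$ and $\II^*$ are the second fundamental forms of the boundaries relative to $c$. Thus the curvature of the domains can compensate for a negative MTW tensor, and when it does, all the singularities of $T$ stay in a compact subset of $X$. If $n=2$ there are no such pairs of nonzero vectors, so this is the case for every cost. We make no claim about almost everywhere boundary regularity when \eqref{intro} fails.

\medskip
The existing boundary theory does not apply here, because $T$ may jump in the interior and sections based at interior points have no convexity. We therefore work only with sections based at boundary points. There are three main ingredients.

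First, \eqref{intro} is the MTW condition for the restriction of $c$ to $\partial X\times\partial Y$, written through a Gauss equation. A similar product of second fundamental forms appears in the examples of \cite{MTW}. We adapt the Kim-McCann proof of Loeper's maximum principle \cite{KM}, in the quantitative form of \cite{GK}, and use the $c$-convexity of the domains to pass from the boundary to the interior. This shows that boundary sections are almost convex.

Second, we prove an engulfing property for these sections, in the spirit of \cite{C92,FM}, by counting volumes. Together with Loeper's tube argument \cite{L}, it gives H\"older continuity at the boundary.

Third, we show that the sections are almost round by means of a monotonicity formula. The idea of using such a formula is due to Collins and Tong \cite{CT}, who treat the quadratic cost. Ours involves only first derivatives of the potentials, so it is not affected by interior singularities. A blow-up and a reflection, as in \cite{CF}, then bring us within the range of the $\e$-regularity theorem.

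\medskip
Section 2 contains the notation and the statements, and Section 3 the proofs of the corollaries. Continuity at the boundary and the necessity of \eqref{intro} are proved in Section 4, and differentiability in Section 5.

\section{Preliminaries and main results}

Let $n\ge2$ and $b:=-c$. We assume the following.

\smallskip
(\textbf{C0}) $c$ is of class $C^4$ in a neighborhood of $\Xb\times\Yb$.

(\textbf{C1}) $D_xb(x,\cdot)$ is injective on $\Yb$ for each $x\in\Xb$.

(\textbf{C2}) $D_yb(\cdot,y)$ is injective on $\Xb$ for each $y\in\Yb$.

(\textbf{C3}) The matrix $M(x,y):=(b_{i,j}(x,y))$ is invertible on $\Xb\times\Yb$.

(\textbf{C4}) $X$ and $Y$ are of class $C^2$. For all $x\in\Xb$ and $y\in\Yb$, the sets $Y_x:=D_xb(x,\Yb)$ and $X_y:=D_yb(\Xb,y)$ are convex and their boundaries have positive principal curvatures.
\smallskip

The last hypothesis is the usual uniform $c$-convexity. Let $\nu=\nu(x)$ and $\nu^*=\nu^*(y)$ be the inner unit normals to $X$ and $Y$. Then $M^{-1}\nu$ is an inner normal to $X_y$, and $M^{-T}\nu^*$ is an inner normal to $Y_x$. For $C^2$ curves $x_t\in\partial X$ and $y_t\in\partial Y$, passing through $x$ and $y$ with velocities $\xi$ and $\eta$, set
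$$
\II(\xi):=\frac{d^2}{dt^2}D_yb(x_t,y)\cdot M^{-1}\nu,\qquad
\II^*(\eta):=\frac{d^2}{dt^2}D_xb(x,y_t)\cdot M^{-T}\nu^* .
$$
These are quadratic forms on the tangent spaces, defined for $(x,y)$ in $\partial X\times\Yb$ and in $\Xb\times\partial Y$ respectively. By (\textbf{C4}) they are positive definite. The \emph{obliqueness} of $(x,y)\in\partial X\times\partial Y$ is
$$\chi(x,y):=\nu^*\cdot M^{-1}\nu .$$
Our condition is the following.

\smallskip
(\textbf{B}) If $(x,y)\in\partial X\times\partial Y$ and $\chi(x,y)>0$, then
$$\chi\,\mtw(\xi,\eta)+\II(\xi)\,\II^*(\eta)\ge0$$
for all $\xi\in T_x\partial X$ and $\eta\in T_y\partial Y$ with $\xi\cdot M\eta=0$.
\smallskip

It is implied by the MTW condition. All these hypotheses are symmetric in $X$ and $Y$. They are unaffected by affine changes of variables, and by adding to $c$ a smooth function of $x$ alone or of $y$ alone.

The densities will always satisfy $\Lambda^{-1}\le f,g\le\Lambda$ for some $\Lambda$. We recall from \cite[Chapters 5 and 10]{V} that there are Lipschitz potentials
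$$u(x)=\max_{y\in\Yb}\{b(x,y)-v(y)\},\qquad v(y)=\max_{x\in\Xb}\{b(x,y)-u(x)\}$$
with the following property. Set
$$G(x,y):=u(x)+v(y)-b(x,y)\ge0,\qquad \Gamma:=\{G=0\}\subset\Xb\times\Yb .$$
Then $\Gamma(x):=\{y:(x,y)\in\Gamma\}$ equals $\{T(x)\}$ for a.e. $x$, and $\nabla u(x)=D_xb(x,T(x))$. Likewise $\Gamma^{-1}(y)=\{T^*(y)\}$ for a.e. $y$, where $T^*$ is the optimal map from $g$ to $f$. In particular
\begin{equation}\label{mass}
|A|\le\Lambda^2|\Gamma^{-1}(A)|\qquad\text{for every compact }A\subset\Yb,
\end{equation}
and symmetrically.

\begin{theorem}\label{t1}
Assume {\rm(\textbf{C0})-(\textbf{C4})} and {\rm(\textbf{B})}, and let $\Lambda^{-1}\le f,g\le\Lambda$. Then for each $x_0\in\partial X$ the set $\Gamma(x_0)$ is a single point $y_0$, and $x_0\mapsto y_0$ is a homeomorphism of $\partial X$ onto $\partial Y$. Moreover $|T(x)-y_0|\le C|x-x_0|^\delta$ for a.e. $x\in X$, where $C,\delta>0$ may depend on $x_0$.
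\end{theorem}

\begin{theorem}\label{t2}
Assume {\rm(\textbf{C0})-(\textbf{C4})} and {\rm(\textbf{B})}, and let $f\in C^\alpha(\Xb)$ and $g\in C^\alpha(\Yb)$ be positive, $0<\alpha<1$. Then there are $\alpha'\in(0,\alpha]$ and relatively open sets $U\subset\Xb$, $U^*\subset\Yb$, containing $\partial X$ and $\partial Y$, such that $u\in C^{2,\alpha'}(U)$ and $T:U\to U^*$ is a $C^{1,\alpha'}$ diffeomorphism. In addition $\chi(x,T(x))>0$ on $\partial X$.
\end{theorem}

\begin{theorem}\label{t3}
Assume {\rm(\textbf{C0})-(\textbf{C4})}, and suppose that {\rm(\textbf{B})} fails. Then there is a positive density $g\in C^\infty(\Yb)$ such that the optimal map from the constant density on $X$ to $g$ has no limit at some point of $\partial X$, even after modification on a null set.
\end{theorem}

So (\textbf{B}) is equivalent to continuity at the boundary for all smooth positive densities, and also to $C^{1,\alpha'}$ regularity near the boundary for all positive H\"older densities.

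\begin{corollary}\label{c1}
If $n=2$, the conclusions of Theorems \ref{t1} and \ref{t2} hold under {\rm(\textbf{C0})-(\textbf{C4})} alone.
\end{corollary}

\begin{corollary}\label{c2}
Let $X,Y$ be bounded convex $C^2$ domains with principal curvatures at least $k>0$, and let $c$ satisfy {\rm(\textbf{C0})}. There is $\bar\delta=\bar\delta(n,k)>0$ such that the conclusions of Theorems \ref{t1} and \ref{t2} hold whenever $\|c+x\cdot y\|_{C^4(\Xb\times\Yb)}\le\bar\delta$. They also hold in the following cases:

$\bullet$ $c=|x-y|^p/p$ with $p>1$, and ${\rm dist}(X,Y)\ge R(n,p,k)$;

$\bullet$ $c=d^2/2$ on a smooth Riemannian manifold, and $X=Y$ is a geodesic ball whose radius is smaller than a constant depending only on the metric and on the center.
\end{corollary}

These thresholds do not depend on the densities. By Loeper's theorem, no such statement is possible for regularity in the whole of $X$.

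\begin{remark}
For $n\ge3$, condition (\textbf{B}) does not follow from (\textbf{C0})-(\textbf{C4}), and $C^4$ cannot be replaced by $C^3$ in Corollary \ref{c2}. Take $X=Y=B_1(e_n)$ and $b=x\cdot y-\e^{7/2}\psi(x/\e,y/\e)$, where $\psi\in C_c^\infty$ equals $(x^1y^2)^2$ near the origin. The perturbation tends to zero in $C^3$, so (\textbf{C0})-(\textbf{C4}) hold for small $\e$. At $(0,0)$ we have $\chi=\II(e_1)=\II^*(e_2)=1$, while $\mtw(e_1,e_2)=-4\e^{-1/2}$.
\end{remark}

The last step of the proof of Theorem \ref{t2} uses the following result. We take the sets $\mathcal C_i$ closed, as in \cite[Lemma 4.1]{CF}.

\begin{theorem}\cite[Theorem 2.2]{CF}\label{tCF}
Let $P,Q\in C^2(\R^{n-1})$ vanish at the origin together with their gradients, and let
\begin{gather*}
\{x^n\ge P(x')\}\cap B_{1/2}\subset\mathcal C_1\subset\{x^n\ge P(x')\}\cap B_2,\\
\{y^n\ge Q(y')\}\cap B_{1/2}\subset\mathcal C_2\subset\{y^n\ge Q(y')\}\cap B_2 .
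\end{gather*}
Let $c$ be a $C^3$ cost satisfying {\rm(\textbf{C1})-(\textbf{C3})}, and let $f,g$ be $C^\alpha$ densities on $\mathcal C_1,\mathcal C_2$. Let $u$ be a $c$-convex function on $\mathcal C_1$, with $c$-subdifferential contained in $B_2$, whose transport map sends $f$ to $g$. If
\begin{multline*}
\|P\|_{C^2}+\|Q\|_{C^2}+\|f-1\|_{L^\infty(\mathcal C_1)}+\|g-1\|_{L^\infty(\mathcal C_2)}\\
+\|c+x\cdot y\|_{C^2(\mathcal C_1\times\mathcal C_2)}+\bigl\|u-\tfrac12|x|^2\bigr\|_{L^\infty(\mathcal C_1)}\le\delta_1,
\end{multline*}
then $u\in C^{2,\alpha'}(\mathcal C_1\cap \overline{B_\rho})$ for some $\rho>0$ and $\alpha'\in(0,\alpha]$. The constant $\delta_1>0$ depends only on $n$, $\alpha$, and upper bounds for $\|c\|_{C^3}$, $\|f\|_{C^\alpha}$, $\|g\|_{C^\alpha}$.
\end{theorem}

\section{Proof of the corollaries}

\noindent\emph{Proof of Corollary \ref{c1}.} Let $\xi,\eta$ be as in (\textbf{B}), with $\xi\ne0$. In the plane, $\xi\cdot M\eta=0$ forces $\eta=\lambda M^{-1}\nu$ for some $\lambda\in\R$. Then $0=\nu^*\cdot\eta=\lambda\chi$, so $\eta=0$. Hence (\textbf{B}) holds. \qed

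\medskip
\noindent\emph{Proof of Corollary \ref{c2}.} For small $\bar\delta$, conditions (\textbf{C1})-(\textbf{C3}) follow from the convexity of $X$ and $Y$. On unit vectors we have $\II,\II^*\ge k-C(n)\bar\delta$ and $|\chi\mtw|\le C(n)\bar\delta$. A closed connected embedded hypersurface with positive principal curvatures bounds a convex set, so (\textbf{C4}) and (\textbf{B}) follow.

For the power cost, fix $x_1\in X$ and $y_1\in Y$, and write $x_1-y_1=Re$ with $|e|=1$. The third and fourth derivatives of $R^{2-p}b$ are $O(1/R)$ on $\Xb\times\Yb$, and its mixed Hessian at $(x_1,y_1)$ is ${\rm Id}+(p-2)e\otimes e$. After a linear change of $y$ and the subtraction of functions of one variable, we are in the previous case for large $R$. In the Riemannian case, $r^{-2}d^2(rx,ry)\to|x-y|^2$ in $C^4_{\rm loc}$ as $r\to0$, in normal coordinates. \qed

\section{Proof of Theorems \ref{t1} and \ref{t3}}

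We write $C$ and $\theta$ for large and small positive constants. The notation $A\lesssim B$ means $A\le CB$, and $A\approx B$ means $A\lesssim B\lesssim A$. In Steps 1-4 the constants depend only on $n,c,X,Y,\Lambda$. By compactness, the maps in (\textbf{C1}) and (\textbf{C2}) are uniformly bi-Lipschitz, and the curvatures of $\partial X_y$ and $\partial Y_x$ lie between two positive constants. Each statement below has a dual one, with $X$ and $Y$ exchanged, which we use freely.

\medskip
\noindent\emph{Proof of Theorem \ref{t1}.}

\step{Step 1: Coordinates adapted to a boundary point.} Fix $x\in\partial X$, and for $y\in\Yb$ write
$$q=D_xb(x,y)=p+q^n\nu,\qquad p\perp\nu .$$
The projection $\Pi$ of $Y_x$ on $\nu^\perp$ is a strictly convex body. For $p\in\Pi$ let $\varphi(p)$ be the least value of $q^n$ in $Y_x$ above $p$. The function $\varphi$ is convex and continuous, and it is $C^2$ in the interior of $\Pi$. The \emph{coordinates adapted to $x$} are
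$$\hat y=(p,s),\qquad s:=q^n-\varphi(p).$$
They map $\Yb$ homeomorphically onto a convex body $\hat Y$, with Jacobian $|\det M(x,y)|\approx1$. We often identify $y$ with $\hat y$.

Since $\chi$ is the $\nu$-component of the normal $M^{-T}\nu^*$, the set $\{s=0\}$ consists of the points $y\in\partial Y$ with $\chi(x,y)\ge0$. Among these, $\chi>0$ exactly when $p$ is interior to $\Pi$. Let $q_0,q_1$ lie on the graph of $\varphi$ with $q_1^n\le q_0^n$, and let $N$ be the inner unit normal at $q_0$. Then $\theta|q_1-q_0|^2\le(q_1-q_0)\cdot N\le|p_1-p_0|$. Hence
\begin{equation}\label{holder}
|y_1-y_0|^2\lesssim|\hat y_1-\hat y_0|\qquad\text{for all }y_0,y_1\in\Yb.
\end{equation}
A \emph{boundary segment} is a curve $y_t=(p_t,0)$ with $p_t$ a nonconstant affine function of $t$. Away from its endpoints it is $C^2$ and $\chi(x,y_t)>0$.

Let $\mathcal F_x$ be the family of functions on $\Yb$ of the form
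$$F=b(z,\cdot)-b(x,\cdot)+\text{constant},\qquad z\in\Xb .$$
Regard $F$ as a function of $q$, and set $\ell:=\partial F/\partial q^n=\partial F/\partial s$. Then
\begin{equation}\label{basic}
\ell=\bigl[D_yb(z,y)-D_yb(x,y)\bigr]\cdot M(x,y)^{-1}\nu\gtrsim|z-x|^2,\qquad |D^2_qF|\lesssim|z-x|^2 .
\end{equation}
The first bound is the uniform convexity of $X_y$. The second follows by Taylor expansion in $z$, because $D_xb(x,\cdot)=q$ is linear in $q$. Thus $|D_q^2F|\lesssim\ell$, and since $Y_x$ is convex,
\begin{equation}\label{ell}
\ell(y_1)\le e^{C|y_1-y_0|}\,\ell(y_0).
\end{equation}
Finally, since $\min_zG(z,y)=0$,
\begin{equation}\label{max}
G(x,\cdot)=\max_{z\in\Xb}\{G(x,\cdot)-G(z,\cdot)\}
\end{equation}
is a maximum of functions in $\mathcal F_x$. In particular it is nondecreasing in $s$.

\step{Step 2: Convexity properties of $\mathcal F_x$.}

\begin{lemma}\label{l1}
Let $x\in\partial X$, let $F\in\mathcal F_x$ correspond to $z$, and let $\phi(t):=F(y_t)$ along a boundary segment. At times when $\chi(x,y_t)>0$:

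{\rm(a)} $\ddot\phi\gtrsim|z-x|^2|\dot p|^2$ if $\chi(x,y_t)\le\chi_0$, where $\chi_0>0$ is a small constant;

{\rm(b)} $\ddot\phi\ge-C|\dot p||\dot\phi|$ if {\rm(\textbf{B})} holds.

\noindent If {\rm(\textbf{B})} fails, one can choose $x$, $z$ and the segment so that $\dot\phi=0$ and $\ddot\phi<0$ at an interior time.
\end{lemma}

\begin{proof}
Fix $t$, and put $y=y_t$, $\eta=\dot y_t$. As $\ddot q=\ddot q^n\nu$, the definition of $\II^*$ gives $\ddot q^n=\II^*(\eta)/\chi$. Hence
$$\ddot\phi=D_q^2F(\dot q,\dot q)+\ell\,\II^*(\eta)/\chi,$$
and (a) follows from \eqref{basic}.

Now regard $\dot\phi$ and $\ddot\phi$ as functions $\mathcal A(z)$ and $\mathcal B(z)$ of $z$. Use on $\Xb$ the variable $r=D_yb(z,y)$, with $r^n:=r\cdot\nu^*$, and the coordinates adapted to $y$. The function $\mathcal A(z)=(r-D_yb(x,y))\cdot\eta$ is affine in $r$ and independent of $r^n$. On the other hand
\begin{equation}\label{down}
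\frac{\partial\mathcal B}{\partial r^n}=\frac{d^2}{dt^2}D_xb(z,y_t)\cdot M(z,y)^{-T}\nu^*=\II^*(\eta)\big|_{(z,y)}\ge0 .
\end{equation}
So it is enough to prove (b) when $z\neq x$ lies on the face $\{s=0\}$ of $\hat X$. The point $x$ lies on this face too. Join $x$ to $z$ by a boundary segment $z_\tau$, $0\le\tau\le1$, and let $\xi=dz_\tau/d\tau$. Then
$$\mathcal A(z_\tau)=\tau\mathcal A(z),\qquad \xi\cdot M(z_\tau,y)\eta=\mathcal A(z).$$
At $\tau=0$ we have $\mathcal B=0$ and $d\mathcal B/d\tau=\xi\cdot\ddot q=0$.

Observe that $\mathcal B=b_{,kl}(z,y)\eta^k\eta^l+r\cdot\ddot y_t+\text{constant}$. If $r$ moves linearly and $z$ has velocity $\xi$, then $b_{ij,k}\xi^i\xi^j+b_{m,k}\ddot z^m=0$. Comparing with \eqref{mtw}, we find $D^2_r\mathcal B(\dot r,\dot r)=\mtw(\xi,\eta)$. Along $z_\tau$ the acceleration of $r$ is $(\II(\xi)/\chi)\,\nu^*$. Together with \eqref{down}, this gives the Gauss equation
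\begin{equation}\label{gauss}
\frac{d^2}{d\tau^2}\mathcal B(z_\tau)=\mtw(\xi,\eta)+\frac{\II(\xi)\,\II^*(\eta)}{\chi}\qquad\text{at }(z_\tau,y),\quad0\le\tau<1 .
\end{equation}

Where $\chi(z_\tau,y)\le\chi_0$ the right hand side is nonnegative, if $\chi_0$ is small. Where $\chi(z_\tau,y)\ge\chi_0$ we have $|\xi|\lesssim1$. There, write $M\eta=w+a\nu$ with $w\perp\nu$. From $0=\nu^*\cdot\eta=\nu^*\cdot M^{-1}w+a\chi$ we get $|w|\gtrsim|\eta|$. The projection $\xi'$ of $\xi$ on $w^\perp$ is tangent to $\partial X$, and it satisfies $\xi'\cdot M\eta=0$ and $|\xi-\xi'|\lesssim|\mathcal A(z)|/|\eta|$. Applying (\textbf{B}) to $(\xi',\eta)$, we see that \eqref{gauss} is at least $-C|\mathcal A(z)||\eta|$. Integrating twice, $\mathcal B(z)\ge-C|\mathcal A(z)||\eta|$. If $\chi(x,y)\ge\chi_0$ then $|\eta|\lesssim|\dot p|$, and (b) follows. Otherwise (b) follows from (a).

If (\textbf{B}) fails for $(x,y,\xi,\eta)$, take boundary segments $y_t$ and $z_\tau$ through $y$ and $x$ with these velocities. Then $\mathcal A(z_\tau)=0$, and \eqref{gauss} gives $\mathcal B(z_\tau)<0$ for small $\tau>0$.
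\end{proof}

Condition (\textbf{B}) is in force for the rest of this proof.

\begin{lemma}\label{l2}
There is a constant $\kappa\in(0,1)$ with the following property, where $L(p,s):=(p,\kappa s)$. For $F\in\mathcal F_x$, $\hat y_0,\hat y_1\in\hat Y$ and $t\in[0,1]$, there is $\omega\in[0,1]$ with $\kappa t\le\omega\le t/\kappa$ and
\begin{equation}\label{convex}
F\bigl(L[(1-t)\hat y_0+t\hat y_1]\bigr)\le(1-\omega)F(\hat y_0)+\omega F(\hat y_1).
\end{equation}
Moreover, along a boundary segment parametrized on $[0,1]$,
\begin{equation}\label{slopes}
\dot\phi(0)\le\lambda_0\,(\phi(1)-\phi(0)),\qquad\dot\phi(1)\ge\lambda_1\,(\phi(1)-\phi(0))
\end{equation}
for some $\lambda_i>0$ with $|\log\lambda_i|\le C|p_1-p_0|$. The first inequality holds if $p_0$ is interior to $\Pi$, and the second if $p_1$ is.
\end{lemma}

\begin{proof}
Let $\phi(t)=F((1-t)p_0+tp_1,0)$ and $a(t)=C|p_1-p_0|\,{\rm sign}\,\dot\phi(t)$. By Lemma \ref{l1}(b), the function $\dot\phi\exp(\int_0^ta)$ is nondecreasing. So $\phi$ is a convex function of the parameter $\omega(t)$ defined by $\omega(0)=0$, $\omega(1)=1$, and $\dot\omega$ proportional to $\exp(-\int_0^ta)$. Since $|\log\dot\omega|\le C|p_1-p_0|$, this proves \eqref{slopes}. It also shows that $\omega\approx t$ and $1-\omega\approx1-t$.

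Let $\ell_-$ and $\ell_+$ be the minimum and the maximum of $\ell$. By \eqref{ell}, $\ell_+\lesssim\ell_-$. For small $\kappa$, the left hand side of \eqref{convex} is therefore at most
$$\phi(t)+\kappa\ell_+\bigl[(1-t)s_0+ts_1\bigr]\le(1-\omega)\bigl(\phi(0)+\ell_-s_0\bigr)+\omega\bigl(\phi(1)+\ell_-s_1\bigr),$$
which is at most the right hand side.
\end{proof}

\step{Step 3: The boundary is sent to the boundary.} The next lemma is a version of Loeper's tube argument.

\begin{lemma}\label{l3}
Let $x\in\partial X$.

{\rm(a)} For every $y=(p,s)$ we have $G(x,y)\gtrsim s^{2n+1}$. In particular, if $y\in\Gamma(x)$ then $y\in\partial Y$ and $\chi(x,y)\ge0$.

{\rm(b)} If $\chi(x,\cdot)\le\chi_0$ on the boundary segment from $y_0$ to $y_1$, then
$$\max\{G(x,y_0),G(x,y_1)\}\gtrsim|p_1-p_0|^{4n}.$$
\end{lemma}

\begin{proof}
Let $a,h\in(0,1]$, and let $\gamma\subset\Yb$ be a curve of diameter $d$ such that
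\begin{equation}\label{tube}
G(z,y')-G(x,y')\ge a|z-x|^2-h\qquad\text{for all }z\in\Xb,\ y'\in\gamma .
\end{equation}
We claim that $h\gtrsim d^2a^{2n-1}$. Let $A$ be the set of points of $\Yb$ within distance $\e:=\sqrt{ah}$ of $\gamma$, so that $|A|\gtrsim d\,\e^{n-1}$. If $y''\in A$ and $G(z,y'')=0$, then
$$0\ge G(z,y'')-G(x,y'')\ge a|z-x|^2-h-C\e|z-x|,$$
so $|z-x|\lesssim\sqrt{h/a}$. By \eqref{mass}, $d\,(ah)^{(n-1)/2}\lesssim(h/a)^{n/2}$, which is the claim.

For (a), take any $h>G(x,y)$ and $\gamma=\{(p,s'):0\le s'\le s/2\}$. By \eqref{basic}, inequality \eqref{tube} holds with $a=\theta s$. For (b), take any $h>\max_iG(x,y_i)$ and let $\gamma$ be the middle third of the segment. By Lemma \ref{l1}(a), inequality \eqref{tube} holds with $a=\theta|p_1-p_0|^2$. In both cases the conclusion is trivial unless we can take $h\le1$.
\end{proof}

\step{Step 4: Boundary sections and engulfing.} For $x\in\partial X$, $y\in\partial Y$ and $h>0$ define
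$$S^*(x,h):=\{G(x,\cdot)\le h\}\subset\Yb,\qquad S(y,h):=\{G(\cdot,y)\le h\}\subset\Xb .$$
They have nonempty interior. We view them in the coordinates adapted to $x$ and to $y$ respectively. If a section contains $(p,s)$, it contains $(p,s')$ for $0\le s'\le s$. Its \emph{base} is the set $D$ of those $p$ for which it contains $(p,0)$, and its \emph{height} $\sigma$ is the maximum of $s$ on it.

\begin{lemma}\label{l4}
Let $S=S^*(x,h)$ have base $D$ and height $\sigma$.

{\rm(a)} $D$ is convex, and $|S|\approx|\conv S|\approx|D|\sigma$.

{\rm(b)} If $y_0\in\Gamma(x)$ and $R\ge1$, then $L\bigl[\hat y_0+\frac\kappa R(S^*(x,Rh)-\hat y_0)\bigr]\subset S$. In particular $|S^*(x,Rh)|\lesssim R^n|S|$.

{\rm(c)} For each $\delta\in(0,1)$ there is a compact set $S'\subset S$ with $|S\setminus S'|\le\delta|S|$ such that, for every $F\in\mathcal F_x$ with $F\le0$ on $S$,
$$\max_S|F|\le C_\delta\min_{S'}|F| .$$
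\end{lemma}

\begin{proof}
Apply \eqref{convex} to the functions in \eqref{max}. This gives (b) and the convexity of $D$. It also gives $L[(1-t)S+tS]\subset S$ for $t\in[0,1]$, so $L^n(\conv S)\subset S$ by Carath\'eodory's theorem. As $|D|\sigma/n\le|\conv S|\le|D|\sigma$, (a) follows.

For (c), let $\bar p$ be the barycenter of $D$, and set
$$S':=\bigl\{(p,s)\in S:\ p\in\e\bar p+(1-\e)D,\ (p,s+\e\sigma)\in S\bigr\}.$$
Then $|S\setminus S'|\le n\e|D|\sigma\le\delta|S|$ for $\e=\theta\delta$. Let $(p,s)\in S'$ and $m:=-F(p,s)$. From $F(p,s+\e\sigma)\le0$ we get $\ell_-\e\sigma\le m$, and therefore $F(p,0)\ge-Cm/\e$. Take any $(p_1,s_1)\in S$. The barycenter satisfies $\bar p\in\frac1np_1+\frac{n-1}nD$, so $p=(1-t)p_0+tp_1$ with $t=\e/n$ and $p_0\in D$. By \eqref{convex},
$$-Cm/\e\le F(p,0)\le\kappa tF(p_1,0)\le\kappa tF(p_1,s_1).\qedhere$$
\end{proof}

\begin{proposition}\label{p1}
Let $x\in\partial X$, $y\in\partial Y$ and $h>0$, with $G(x,y)\le h$. Put $S=S(y,h)$ and $S^*=S^*(x,h)$. Then
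$$G\le Ch\quad\text{on }S\times S^*,\qquad|S|\approx|S^*|\lesssim h^{n/2}.$$
\end{proposition}

\begin{proof}
Let $A\subset S^*$ be the set given by Lemma \ref{l4}(c) with $\delta=1/2$, and let $Z:=\Gamma^{-1}(A)$. By \eqref{mass}, $|Z|\gtrsim|S^*|$. For $z\in Z$, the function $G(x,\cdot)-G(z,\cdot)-h$ belongs to $\mathcal F_x$, is nonpositive on $S^*$, and is at least $-h$ at some point of $A$. Hence it is at least $-Ch$ on $S^*$. That is,
\begin{equation}\label{Z}
G\le C_1h\qquad\text{on }Z\times S^*,
\end{equation}
where we take $C_1\ge1$. Since $y\in S^*$, we have $Z\subset S_1:=S(y,C_1h)$. So $|S^*|\lesssim|S_1|\lesssim|S|$, and by symmetry $|S|\approx|S^*|$.

It follows that $|Z|\gtrsim|S_1|$. Therefore $Z$ meets the subset $S_1'$ of $S_1$ given by Lemma \ref{l4}(c), for a suitable constant $\delta$. Fix $y'\in S^*$. The function $G(\cdot,y)-G(\cdot,y')-C_1h$ is nonpositive on $S_1$, and by \eqref{Z} it is at least $-2C_1h$ on $Z$. So it is at least $-Ch$ on $S_1\supset S$. This proves that $G\le Ch$ on $S\times S^*$.

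For $z\in S$, the function $F_z:=b(z,\cdot)-b(x,\cdot)$ now has oscillation at most $Ch$ on $S^*$. Let $D$ and $\sigma$ be the base and the height of $S^*$, let $\bar p$ be the barycenter of $D$, and let $\bar y=(\bar p,0)$. By \eqref{ell} and \eqref{slopes},
$$0\le\partial_sF_z(\bar y)\le Ch/\sigma,\qquad\nabla_pF_z(\bar y)\cdot(p-\bar p)\le Ch\quad\text{for all }p\in D .$$
So $\nabla_{(p,s)}F_z(\bar y)$ lies in a set that does not depend on $z$ and has measure at most $Ch^n/(|D|\sigma)$. The map $z\mapsto\nabla_{(p,s)}F_z(\bar y)$ is $D_yb(\cdot,\bar y)$ followed by an affine map with determinant $\pm1/\det M(x,\bar y)$. Hence $|S|\lesssim h^n/|S^*|$.
\end{proof}

\step{Step 5: H\"older decay of the sections.} Let $(x_0,y_0)\in\Gamma$ with $x_0\in\partial X$. By Lemma \ref{l3}(a), $y_0\in\partial Y$ and $\chi(x_0,y_0)\ge0$. From now on constants may depend on this pair. We change variables affinely and subtract functions of one variable from $b$, $u$ and $v$, leaving $G$ unchanged, so that
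\begin{equation}\label{norm}
\begin{gathered}
x_0=y_0=0,\qquad M(0,0)={\rm Id},\qquad b(\cdot,0)=b(0,\cdot)=0,\\
u=G(\cdot,0),\qquad v=G(0,\cdot).
\end{gathered}
\end{equation}
We use on $\Xb$ the coordinates adapted to $y_0$, and on $\Yb$ those adapted to $x_0$. Both vanish at the origin. By Proposition \ref{p1},
\begin{equation}\label{bbound}
|b(x,y)|\le C\bigl(u(x)+v(y)\bigr)\qquad\text{on }\Xb\times\Yb .
\end{equation}
We claim that for some $\delta>0$
\begin{equation}\label{decay}
|x|\le Cu(x)^\delta\quad\text{on }\Xb,\qquad|y|\le Cv(y)^\delta\quad\text{on }\Yb .
\end{equation}
By symmetry we need only the second inequality. By \eqref{holder} and Lemma \ref{l3}(a), it suffices to bound $v(p,s)$ from below by a power of $|p|$.

\smallskip
\emph{- Case 1: $\chi(0,0)>0$.} The points $x=(p,0)$ with $|p|$ small fill a neighborhood of $0$ in $\partial X$, and $|x|\approx|p|$ there. Take such an $x$, and let $y\in\Gamma(x)$. Then $y\in\partial Y$. Apply Proposition \ref{p1} to the pair $(0,y)$, with any $h>v(y)$. Its sections contain $x$ and $0$ respectively, so $u(x)=G(x,0)\le Cv(y)$. By \eqref{slopes}, for $|p|$ small,
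$$p\cdot\nabla_pb(x,y)\ge e^{-C|p|}\,b(x,y)=e^{-C|p|}\bigl(u(x)+v(y)\bigr)\ge(1+\beta)u(x),$$
with a constant $\beta\in(0,1)$. As $u-b(\cdot,y)$ has a minimum at $x$, the left hand side is the radial derivative of the Lipschitz function $u(\cdot,0)$ wherever that derivative exists. Integrating along rays, $u(x)\le C|x|^{1+\beta}$ for $x\in\partial X$ near $0$.

Now let $y=(p,s)$ be any point of $\Yb$. For $x\in\partial X$ near $0$,
$$v(y)\ge b(x,y)-u(x)\ge p\cdot x-C|x|^{1+\beta}.$$
Choosing $x$ with tangential component $\theta|p|^{1/\beta-1}p$, we get $v(y)\gtrsim|p|^{1+1/\beta}$.

\smallskip
\emph{- Case 2: $\chi(0,0)=0$.} We first show that $\Gamma(x_0)=\{y_0\}$. Otherwise, by Lemma \ref{l3}(a) and \eqref{convex}, $\Gamma(x_0)$ contains a boundary segment. Its interior points have $\chi>0$, and Case 1 applied at one of them says that $\Gamma(x_0)$ is a single point, a contradiction. Hence $S^*(0,h)$ shrinks to the origin as $h\to0$, and $\chi(0,\cdot)\le\chi_0$ on its base for small $h$. Lemma \ref{l3}(b) then gives $v(p,s)\ge v(p,0)\gtrsim|p|^{4n}$.

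\smallskip
This proves \eqref{decay}. In particular $\Gamma(x_0)=\{y_0\}$, and symmetrically $\Gamma^{-1}(y)$ is a single point of $\partial X$ for each $y\in\partial Y$. Since $\Gamma$ is compact, it induces a homeomorphism between the boundaries. Finally, if $(x,y)\in\Gamma$ then $v(y)\le b(x,y)\le C|x|$, so $|y|\le C|x|^\delta$. \qed

\bigskip
\noindent\emph{Proof of Theorem \ref{t3}.} We follow the scheme of Loeper's counterexample \cite{L}. By Lemma \ref{l1} there are $x\in\partial X$, $z\in\Xb$ and a boundary segment $y_t=(p_t,0)$, $-1\le t\le1$, such that the functions $m_t:=b(\cdot,y_t)-b(x,y_t)$ satisfy
\begin{equation}\label{bad}
m_0(z)>\max\{m_{-1}(z),m_1(z)\}.
\end{equation}
Let $u_\infty:=\max\{m_{-1},m_1\}$. It is a potential for the optimal transport from the constant density on $X$ to a measure $\mu$ supported on $\{y_{-1},y_1\}$. Choose positive densities $g_k\in C^\infty(\Yb)$ converging weakly to $\mu$. Let $T_k$ be the optimal maps, and normalize their potentials by $u_k(x)=0$. The functions $u_k$ are equi-Lipschitz. By stability and uniqueness of optimal plans \cite[Theorems 5.20 and 10.28]{V}, every limit of them has gradient $\nabla u_\infty$ a.e. So $u_k\to u_\infty$ uniformly.

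Suppose that each $T_k$ has an essential limit $T_k(x')$ at every $x'\in\partial X$. Then $u_k$ is differentiable at $x'$ relative to $\Xb$, with gradient $D_xb(x',T_k(x'))$, and
\begin{equation}\label{supp}
u_k(z)\ge u_k(x')+b(z,T_k(x'))-b(x',T_k(x')).
\end{equation}
For $x'\in\partial X$ we have $u_\infty(x')\ge\frac12(m_{-1}+m_1)(x')\ge p_0\cdot(x'-x)-C|x'-x|^2$. Let $x_k$ minimize
$$u_k(x')-p_0\cdot(x'-x)+(C+1)|x'-x|^2$$
over $x'\in\partial X$. Then $x_k\to x$, and the tangential gradient of $u_k$ at $x_k$ tends to $p_0$. Along a subsequence, $T_k(x_k)$ therefore converges to a point $y=(p_0,s)$ with $s\ge0$. By \eqref{supp} and \eqref{basic},
$$u_\infty(z)\ge b(z,y)-b(x,y)\ge m_0(z),$$
which contradicts \eqref{bad}. \qed

\section{$C^{2,\alpha}$ regularity}

\noindent\emph{Proof of Theorem \ref{t2}.} Fix $(x_0,y_0)\in\Gamma\cap(\partial X\times\partial Y)$ and normalize as in \eqref{norm}. A dilation $(x,y)\mapsto(\lambda x,y/\lambda)$, followed by multiplication of both densities by the same constant, gives in addition $f(0)=g(0)=1$. Let $\gamma:=({\rm id},T)_\sharp f$ be the optimal plan. By \eqref{decay}, after decreasing $\delta$,
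\begin{equation}\label{dens}
f\,dx=\bigl(1+O(u^\delta)\bigr)d\hat x,\qquad g\,dy=\bigl(1+O(v^\delta)\bigr)d\hat y .
\end{equation}
We write $S_h:=\{u\le h\}$ and $S_h^*:=\{v\le h\}$, for $0<h\le h_0:=\max G$. In integrals over $\hat X$, the symbol $v$ stands for $v\circ T$.

\step{Step 1: A radial inequality.} Let $\hat\nabla$ be the gradient in adapted coordinates. We claim that, for a.e. $x\in X$,
\begin{equation}\label{radial}
\hat x\cdot\hat\nabla u\ge(1-Cu^\delta)(u+v).
\end{equation}
The dual inequality for $v$ follows by symmetry.

Let $y=T(x)$ and $F:=b(\cdot,y)$, so that $F(0)=0$, $F(x)=u+v$ and $\hat\nabla F(x)=\hat\nabla u(x)$. We may assume $y\ne0$. Let $\hat x=(p,s)$, let $\bar x$ be the point $(p,0)$, and let $r,\bar r$ be the images of $x,\bar x$ under $D_yb(\cdot,0)$. Since $u(\bar x)\le u(x)$, \eqref{decay} gives $\rho:=|r|+|\bar r|\lesssim u^\delta$. By \eqref{bbound} both $|F(x)|$ and $|F(\bar x)|$ are at most $C(u+v)$. By \eqref{ell} it follows that $\ell s\lesssim u+v$, where $\ell:=\ell(\bar x)$.

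Consider the excess $\mathcal E:=\hat x\cdot\hat\nabla F-F$. By the chain rule,
$$\mathcal E(x)=H(r)+\bigl(p\cdot\nabla\varphi(p)-\varphi(p)\bigr)\ell(x),\qquad H(r):=r\cdot\nabla_rF-F,$$
and likewise at $\bar x$. With $\lambda:=\ell(x)/\ell(\bar x)=1+O(s)$, this yields
$$\mathcal E(x)=\lambda\,\mathcal E(\bar x)+H(r)-\lambda H(\bar r).$$
We have $H(0)=0$, $\nabla H=(D^2_rF)\,r$ and $|D_r^2F|\lesssim\ell$. Hence $|H(r)-\lambda H(\bar r)|\lesssim\rho\,\ell s$. On the other hand, \eqref{slopes} gives $\mathcal E(\bar x)\ge-C|p||F(\bar x)|$. So $\mathcal E(x)\ge-C\rho(u+v)$, which is \eqref{radial}.

\step{Step 2: The monotonicity formula.} Define
\begin{gather*}
I(h):=\int_{\hat X}e^{-u/h}d\hat x+\int_{\hat Y}e^{-v/h}d\hat y,\\
\mathcal D(h):=\int\frac{u-v}h\bigl(e^{-v/h}-e^{-u/h}\bigr)d\gamma\ \ge0 .
\end{gather*}
By Lemma \ref{l4}(b) and Proposition \ref{p1},
\begin{equation}\label{I}
h^n\lesssim I(h)\approx|S_h|\approx|S_h^*|\lesssim h^{n/2},\qquad I(2h)\lesssim I(h).
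\end{equation}

\begin{lemma}\label{l5}
For $0<h\le h_0$,
\begin{equation}\label{mono}
h\frac d{dh}\log\bigl(h^{-n/2}I(h)\bigr)+\frac{\mathcal D(h)}{2I(h)}\le Ch^\delta .
\end{equation}
Consequently
\begin{equation}\label{vol}
|S_h|\approx|S_h^*|\approx I(h)\approx h^{n/2},\qquad\int_0^{h_0}\frac{\mathcal D(h)}{I(h)}\frac{dh}h<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $w\ge0$ be a homogeneous polynomial of degree $k$ in $\hat x$. The set $\hat X$ is convex and contains the origin. The function $u$ is locally Lipschitz in its interior, and $\hat x\cdot\hat\nabla u$ is bounded from below by \eqref{radial}. We may thus integrate $-w\,\hat x\cdot\hat\nabla e^{-u/h}$ by parts along rays, and the boundary term is nonpositive. With \eqref{radial} this gives
\begin{equation}\label{parts}
\int_{\hat X}w\,(1-Cu^\delta)\frac{u+v}h\,e^{-u/h}d\hat x\le(n+k)\int_{\hat X}w\,e^{-u/h}d\hat x .
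\end{equation}

Use \eqref{parts} first with $w=1$ and $2h$ in place of $h$. On the set $\{Cu^\delta>1/2\}$ the integrand is $O(h^{-1}e^{-\theta/h})=O(h^n)$. By \eqref{I} we obtain $\int\frac{u+v}he^{-u/2h}d\hat x\lesssim I(h)$, and therefore
\begin{equation}\label{err}
\int_{\hat X}u^\delta\Bigl(1+\frac uh\Bigr)^2\,\frac{u+v}h\,e^{-u/h}d\hat x\lesssim h^\delta I(h).
\end{equation}
This controls the error in \eqref{parts}. By \eqref{dens} it also controls the error made in replacing $d\hat x$ by $d\gamma$. Adding \eqref{parts}, with $w=1$, to its dual, we find
$$\int\frac{u+v}h\bigl(e^{-u/h}+e^{-v/h}\bigr)d\gamma\le(n+Ch^\delta)I(h).$$
The left hand side equals
$$2\int\Bigl(\frac uhe^{-u/h}+\frac vhe^{-v/h}\Bigr)d\gamma+\mathcal D(h)=2hI'(h)+\mathcal D(h)+O\bigl(h^\delta I(h)\bigr).$$
This proves \eqref{mono}. Integrating it over $[h,h_0]$ against $dh/h$, and using the upper bound in \eqref{I}, we get \eqref{vol}.
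\end{proof}

\step{Step 3: The sections are almost round.} For a nonzero linear function $l$ of $\hat x$, let $W_l(h):=\max_{S_h}|l|$. We claim that for every $\e>0$
\begin{equation}\label{width}
W_l(H)\le C_\e(H/h)^{1/2+\e}\,W_l(h)\qquad\text{for }0<h\le H\le h_0,
\end{equation}
with $C_\e$ independent of $l$. The same then holds for $S_h^*$.

If $(p,s)\in S_{Rh}$ with $R\ge1$, Lemma \ref{l4}(b) shows that $\frac\kappa R(p,\kappa s)$ and $\frac\kappa R(p,0)$ belong to $S_h$. Hence $|l|\lesssim(1+u/h)W_l(h)$ on $\hat X$. Moreover, the slab $\{|l|\le tW_l(h)\}$ contains at most a fraction $Ct$ of the volume of $\conv S_h$, and so of $S_h$, by Lemma \ref{l4}(a). It follows that
$$J(h):=\int_{\hat X}l^2e^{-u/h}d\hat x\approx W_l(h)^2I(h),\qquad\int_{\hat X}l^4e^{-u/h}d\hat x\lesssim W_l(h)^4I(h).$$
Write $2u=(u+v)+(u-v)$. By \eqref{parts} with $w=l^2$, and by \eqref{err},
$$2hJ'(h)\le(n+2+Ch^\delta)J(h)+\int_{\hat X}l^2\frac{(u-v)_+}h\,e^{-u/h}d\hat x .$$
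Where $u>v$ we have $e^{-v/h}-e^{-u/h}\ge\frac{u-v}he^{-u/h}$. So, by the Cauchy-Schwarz inequality, the last integral is at most $CW_l(h)^2\sqrt{I\mathcal D}\lesssim J\sqrt{\mathcal D/I}$. Divide by $J$ and integrate over $[h,H]$ against $dh/h$. By \eqref{vol} and Cauchy-Schwarz again,
$$\log\frac{J(H)}{J(h)}\le\frac{n+2}2\log\frac Hh+C+C\sqrt{\log\frac Hh}\,.$$
As $J(h)\approx W_l(h)^2h^{n/2}$, this proves \eqref{width}.

Let $E_h:=\conv(S_h\cup-S_h)$, in adapted coordinates. Since $0\in S_h$, we have $|E_h|\approx|\conv S_h|\approx h^{n/2}$. Taking $H=h_0$ in \eqref{width} shows that $E_h$ contains a ball of radius $\theta_\e h^{1/2+\e}$. The bound on its volume then bounds its diameter. Renaming $\e$, we conclude that for every $\e>0$
\begin{equation}\label{round}
B_{\theta_\e h^{1/2+\e}}\subset E_h\subset B_{C_\e h^{1/2-\e}} .
\end{equation}
The same holds for $E_h^*:=\conv(S_h^*\cup-S_h^*)$. From now on $\e:=1/20$.

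\step{Step 4: Obliqueness.} Let $r=D_yb(x,0)$ and $q=D_xb(0,y)$. By \eqref{basic} and \eqref{norm},
\begin{equation}\label{taylor}
b(x,y)=r\cdot q+O(|r|^2|q|^2),\qquad r=x+O(|x|^2),\quad q=y+O(|y|^2).
\end{equation}
Suppose that $\chi(0,0)=\nu\cdot\nu^*$ vanishes. After a rotation, $\nu=e_n$ and $\nu^*=e_1$. Index the components of $r$ and $q$ by subscripts. The adapted coordinates on $\Xb$ are then $p=(r_2,\dots,r_n)$ and the height $s$ in the direction $e_1$. Note that $r_n\ge0$ on $X_{y_0}$ and $r_n\approx|r|^2$ on $\partial X_{y_0}$.

Let $h$ be small. By \eqref{round}, there is a point $x=(p,0)\in S_h$ with $r_n\gtrsim h^{1/2+\e}$ and $|p|\lesssim h^{1/2-\e}$. Then $|p|^2\ll r_n$, so $|r_1|\approx\sqrt{r_n}$ and the point $(0,r_2,\dots,r_n)$ is interior to $X_{y_0}$. Since $s=0$, we must have $r_1<0$. Thus
$$r_1\le-\theta h^{1/4+\e/2},\qquad r_n>0,\qquad|r_2|+\dots+|r_n|+|r|^2\lesssim h^{1/2-\e}.$$
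In the same way there is $y\in S^*_h$ with
$$q_1\ge\theta h^{1/2+\e},\qquad q_n<0,\qquad|q_1|+\dots+|q_{n-1}|+|q|^2\lesssim h^{1/2-\e}.$$
By \eqref{taylor}, $b(x,y)\le-\theta h^{3/4+3\e/2}+Ch^{1-2\e}$. For small $h$ this contradicts the bound $|b(x,y)|\le Ch$ from \eqref{bbound}. Hence $\chi(x_0,y_0)>0$.

\step{Step 5: Blow-up.} Because $\nu\cdot\nu^*>0$, a change of variables $(x,y)\mapsto(Ax,A^{-T}y)$ with $|\det A|=1$ makes $\nu=\nu^*=e_n$. It preserves our normalizations, so Steps 1-3 apply in the new variables. The adapted coordinates are now bi-Lipschitz near the origin, and by \eqref{taylor}
\begin{equation}\label{cubic}
\begin{gathered}
\hat x=x+O(|x|^2),\qquad\hat y=y+O(|y|^2),\\
b(x,y)=x\cdot y+O\bigl(|x||y|(|x|+|y|)\bigr).
\end{gathered}
\end{equation}
By \eqref{round}, $|x|\lesssim u(x)^{1/2-\e}$ and $|y|\lesssim v(y)^{1/2-\e}$.

If $S_h$ has base $D$ and height $\sigma$, then $E_h$ is comparable, up to constant dilations, to $\conv(D\cup-D)\times[-\sigma,\sigma]$. By John's lemma and \eqref{vol}, there is a matrix $A_h={\rm diag}(A_h',a_h)$ with $a_h>0$ and $\det A_h=1$ such that
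$$\theta\sqrt h\,A_hB_1\subset E_h\subset C\sqrt h\,A_hB_1 .$$
By \eqref{round}, $\|A_h\|+\|A_h^{-1}\|\lesssim h^{-\e}$. By \eqref{bbound} and \eqref{cubic}, $|\hat x\cdot\hat y|\le Ch$ on $S_h\times S_h^*$. Hence $E_h^*\subset C\sqrt h\,A_h^{-T}B_1$. Set
\begin{gather*}
x=\sqrt h\,A_h\tilde x,\qquad y=\sqrt h\,A_h^{-T}\tilde y,\\
u_h(\tilde x)=\frac{u(x)}h,\qquad v_h(\tilde y)=\frac{v(y)}h,\qquad b_h(\tilde x,\tilde y)=\frac{b(x,y)}h,
\end{gather*}
and let $X_h,Y_h,f_h,g_h,\Gamma_h$ be the rescaled domains, densities and contact set. The bound on $A_h^{\pm1}$ shows that, on bounded sets and as $h\to0$:

-- $b_h\to\tilde x\cdot\tilde y$ in $C^3$, and $f_h,g_h\to1$ in $C^\alpha$;

-- $X_h$ and $Y_h$ are epigraphs of functions that vanish to first order at the origin and tend to zero in $C^2$.

\smallskip
Next we show that no mass escapes to infinity. Let $y\in\Yb$ and $H:=\max\{v(y),h\}$. By \eqref{width}, $|A_h^T\hat y|\lesssim(H/h)^{2/3}\sqrt h$. Also $|A_h^T(y-\hat y)|\lesssim h^{-\e}H^{1-2\e}\lesssim(H/h)^{2/3}\sqrt h$. Hence
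$$|\tilde y|\lesssim(1+v_h(\tilde y))^{2/3}.$$
Suppose that $(\tilde x,\tilde y)\in\Gamma_h$ and $|\tilde x|\le R$, where $R\ge1$. Then $|x|\lesssim Rh^{1/2-\e}$, so the error in the last formula of \eqref{cubic} is at most $CR^2h^{1/2-3\e}H$. Therefore
$$u_h(\tilde x)+v_h(\tilde y)=b_h(\tilde x,\tilde y)\le CR(1+v_h(\tilde y))^{2/3}+CR^2h^{1/2-3\e}(1+v_h(\tilde y)).$$
For small $h$, this bounds $u_h(\tilde x)$, $v_h(\tilde y)$ and $|\tilde y|$ in terms of $R$. The same is true with the two variables exchanged.

It follows that $u_h$ and $v_h$ are locally equi-Lipschitz. Along a sequence $h\to0$ they converge locally uniformly to functions $u_0,v_0\ge0$ on $\mathbb H:=\{x^n\ge0\}$, with $u_0(0)=0$ and
$$u_0(x)=\max_{y\in\mathbb H}\{x\cdot y-v_0(y)\},\qquad v_0(y)=\max_{x\in\mathbb H}\{x\cdot y-u_0(x)\}.$$
The rescaled plans converge, along a further subsequence, to a measure concentrated on $\{u_0(x)+v_0(y)=x\cdot y\}$. By the bounds above, both of its marginals are the Lebesgue measure on $\mathbb H$. So $u_0$ is convex and nondecreasing in $x^n$, and $\nabla u_0$ preserves the Lebesgue measure on $\mathbb H$.

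The even extension $w(x):=u_0(x',|x^n|)$ is thus convex, and $\nabla w$ preserves the Lebesgue measure on $\R^n$. Almost every vector is a subgradient of $w$ at no more than one point. Hence $|\partial w(E)|=|(\nabla w)^{-1}(\partial w(E))|=|E|$ for every Borel set $E$. In other words, $w$ is an entire Alexandrov solution of $\det D^2w=1$. By the J\"orgens-Calabi-Pogorelov theorem \cite[Section 4.3]{F}, it is a quadratic polynomial. It is even in $x^n$, nonnegative, and vanishes at the origin. After multiplying $A_h$ by a fixed block diagonal matrix of determinant one, we may therefore assume that
$$u_0(x)=\tfrac12|x|^2,\qquad v_0(y)=\tfrac12|y|^2 .$$
In particular, $\Gamma_h$ converges locally to the diagonal of $\mathbb H\times\mathbb H$.

\step{Step 6: Conclusion.} Let $\mathcal C_1:=\overline{X_h}\cap\overline{B_1}$ and $\mathcal C_2:=\Gamma_h(\mathcal C_1)$. For small $h$ in our sequence,
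$$\overline{Y_h}\cap B_{1/2}\subset\mathcal C_2\subset\overline{Y_h}\cap B_{5/4}.$$
Almost every point of $Y_h$ has a single preimage under $\Gamma_h$, so the rescaled map sends $f_h\mathbf 1_{\mathcal C_1}$ to $g_h\mathbf 1_{\mathcal C_2}$. Take $X_h\cap B_{3/2}$ and $Y_h\cap B_{3/2}$ as ambient domains. By Step 5, the hypotheses of Theorem \ref{tCF} hold for the cost $-b_h$ once $h$ is small. Scaling back, $u$ is of class $C^{2,\alpha'}$ in a neighborhood of $x_0$ in $\Xb$. By symmetry, the same is true of $v$ near $y_0$.

By compactness, $u$ and $v$ are $C^{2,\alpha'}$ in neighborhoods of the whole boundaries, for some $\alpha'\in(0,\alpha]$. The identities
$$D_xb(x,T(x))=\nabla u(x),\qquad D_yb(T^*(y),y)=\nabla v(y)$$
show that $T$ and $T^*$ are $C^{1,\alpha'}$ there. In these neighborhoods $\Gamma(x)=\{T(x)\}$ and $\Gamma^{-1}(y)=\{T^*(y)\}$, and $T(\partial X)=\partial Y$ by Theorem \ref{t1}. So, after shrinking the neighborhoods, $T$ and $T^*$ are inverse to each other. The inequality $\chi(x,T(x))>0$ was proved in Step 4. \qed

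\end{document}
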